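\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\D{\mathbb D}
\newcommand\rikmu{R^\infty(K,\mu)}
\newcommand\area{{\mathfrak m}}
\newcommand\CT{{\mathcal C}}
\newcommand\NN{{\mathcal N}}
\newcommand\TT{{\mathcal T}}
\newcommand\PP{{\mathcal P}}
\newcommand\avg{\operatorname*{avg}}
\newcommand\dist{\operatorname{dist}}
\newcommand\diam{\operatorname{diam}}

\begin{document}

\title[Bezout Equations]{Bezout Equations in Weak-Star Closed Algebras of Analytic Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

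\begin{abstract}
L. Yang proved that a function in a pure algebra $\rikmu$ is invertible when its image under Chaumat's map is bounded away from zero. We extend this theorem to finitely many functions. For every $K$ and $\mu,$ each function analytic near their joint range on the envelope operates on them, and they generate a weak-star dense ideal if that range omits the origin. We then solve the Bezout equation with bounds on a class of infinitely connected domains. In particular, the corona theorem holds on the complement of every uniformly disconnected compact set, such as the square of the middle-thirds Cantor set.
\end{abstract}
\maketitle

\section{\textbf{Introduction}}

Let $K\subset\C$ be compact and let $\mu\ne0$ be a finite positive Borel measure on $K.$ Write $\text{Rat}(K)$ for the rational functions with no poles on $K,$ $\rikmu$ for their weak-star closure in $L^\infty(\mu),$ and $\area$ for area measure. The algebra $\rikmu$ is {\em pure} if it has no nonzero direct summand of the form $L^\infty(\mu|_\Delta).$ A point $\lambda\in K$ lies in the {\em envelope} $E$ when evaluation at $\lambda$ on $\text{Rat}(K)$ is represented by a complex measure $\mu_\lambda\ll\mu$ with no atom at $\lambda.$ The formula $\rho(f)(\lambda)=\int f\,d\mu_\lambda$ defines {\em Chaumat's map}. In the pure case, $\rho$ is an isometric algebra isomorphism of $\rikmu$ onto $R^\infty(\overline E,\area_E)$ (see \cite{cha74} or \cite[Chapter VI]{conway}).

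Yang \cite[Theorem 1.1]{y1} settled a conjecture of Dudziak \cite{dud84} by showing that $f$ is invertible in a pure $\rikmu$ exactly when $|\rho(f)|$ is essentially bounded below on $E.$ His proof rests on Tolsa's theorems on analytic capacity and on Paramonov's approximation scheme. He later carried these methods over to $R^t(K,\mu)\cap L^\infty(\mu)$ \cite{y2} and to multiplier algebras of subnormal operators \cite{y3}.

We study the same question for a tuple $f=(f_1,\dots,f_n)$ in $\rikmu.$ Let $X_f\subset\C^n$ be the essential range of $\rho(f)=(\rho(f_1),\dots,\rho(f_n))$ with respect to $\area_E.$ On $\C^n$ we use the Euclidean norm and the bilinear product $a\cdot w=\sum a_jw_j.$ Our first theorem places no restriction on $K$ or $\mu$ beyond purity.

\begin{theorem}\label{Calculus}
Suppose that $\rikmu$ is pure and $f_1,\dots,f_n\in\rikmu.$

(1) If $\Phi$ is of class $C^2$ near $X_f$ and $\bar\partial\Phi=0$ at each point of $X_f,$ then there is a unique $u\in\rikmu$ with $\rho(u)=\Phi(\rho(f)),~\area_E$-a.a.

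(2) If $0\notin X_f,$ then the ideal generated by $f_1,\dots,f_n$ is weak-star dense in $\rikmu.$
\end{theorem}

Yang's theorem is the case $n=1,$ $\Phi(w)=1/w$ of (1). For $n\ge2,$ part (1) does not follow from the Banach algebra functional calculus, because the joint spectrum of $f$ is not known to equal $X_f.$ Our proof makes no use of analytic capacity.

The ideal statement would be the corona theorem: if $0\notin X_f,$ then $f\cdot g=1$ for some tuple $g$ in $\rikmu.$ For arbitrary $K$ and $\mu$ this would settle the open corona problem for plane domains (Remark \ref{Open}), and we do not prove it. We do prove it for the following domains.

\begin{definition}\label{TreeDef}
Let $F\subset\C$ be a nonempty compact set such that $\Omega=\C_\infty\setminus F$ is connected, and let $A\ge1$ and $0<\theta\le\frac18.$ We call $\Omega$ a {\em tree domain} with constants $A,\theta$ if there are $\ell_0>0$ and a rooted tree $\TT$ of bounded, piecewise smooth Jordan domains with the following properties, where $\ell(Q)=\ell_0\theta^j$ for $Q$ in generation $j.$

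(T1) $Q$ meets $F,$ the length of $\partial Q$ is at most $A\ell(Q),$ and $\dist(\partial Q,F)\ge8\ell(Q).$

(T2) The closures of the children of $Q$ are disjoint subsets of $Q.$

(T3) The root contains $F.$ If $Q$ has children, they cover $F\cap Q.$ Otherwise $F\cap Q$ is connected.
\end{definition}

\begin{theorem}\label{Corona}
Let $\Omega$ be a tree domain with constants $A,\theta.$ If $f:\Omega\to\C^n$ is analytic and $0<\delta\le|f|\le1,$ then there is an analytic $g:\Omega\to\C^n$ with
\[
f\cdot g=1,\qquad |g|\le C(A,\theta,n,\delta).
\]
\end{theorem}

A compact set $F$ is {\em uniformly disconnected} if, for some $c>0,$ no two distinct points $x,y\in F$ are joined by a finite chain in $F$ with steps at most $c|x-y|.$ For Cantor sets this is equivalent to the complement having a pants decomposition with bounded cuff lengths \cite[Theorem 1.2]{fv}.

\begin{corollary}\label{Cantor}
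The corona theorem holds for $H^\infty(\C_\infty\setminus F)$ whenever $F$ is uniformly disconnected. In particular, it holds when $F$ is the square of the middle-thirds Cantor set.
\end{corollary}

The last set has dimension greater than one, so it is not removable. After Carleson's theorem for the disk \cite{c62}, the corona theorem was obtained for several classes of infinitely connected domains. These include the domains of Gamelin \cite{g70}, Behrens \cite{b70}, and Jones and Marshall \cite{jm85}, Denjoy domains \cite{c83,gj85}, and complements of subsets of smooth curves \cite{m87,eg} or of homogeneous subsets of Lipschitz graphs \cite{nd}. The work closest to Corollary \ref{Cantor} is that of Handy \cite{h}, who treated square Cantor sets in which the proportion removed tends to zero fast enough. We know of no earlier proof for the middle-thirds square. Theorem \ref{Corona} does not contain these earlier results. It requires no lower bound on the capacity of $F,$ and $F$ need not lie on a curve of any prescribed regularity.

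If $S$ is a subnormal operator, $K=\sigma(S),$ and $\mu$ is a scalar spectral measure for its minimal normal extension, then $\rikmu$ has a multiplicative functional calculus $f\mapsto f(S)$ (see \cite{dud84}). We obtain a version of the spectral inclusion in \cite[Corollary 1.2]{y1} for tuples.

\begin{corollary}\label{Joint}
Suppose that $\rikmu$ is pure, that $E$ agrees up to area zero with a conformal image $\Omega$ of a tree domain, and that $\rho(\rikmu)=H^\infty(\Omega).$ Then the joint spectrum of every tuple $f$ in $\rikmu$ is $X_f.$ If $K$ and $\mu$ come from a subnormal operator $S,$ then the Taylor spectrum of $(f_1(S),\dots,f_n(S))$ is contained in $X_f.$
\end{corollary}

Section 2 collects the known facts that we use, and section 3 proves Theorem \ref{Calculus}. In section 4 we approximate a tree domain by finitely connected domains and study the moments of annihilating measures. Section 5 contains the main estimate, an embedding theorem for the Cauchy transforms of these measures. Theorem \ref{Corona} and its corollaries are proved in section 6.

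\section{\textbf{Preliminaries}}

The Cauchy transform $\CT\nu(z)=\int(\zeta-z)^{-1}d\nu(\zeta)$ of a compactly supported measure converges absolutely $\area$-a.a. and satisfies $\bar\partial\CT\nu=-\pi\nu.$ A measure on $K$ annihilates $\text{Rat}(K)$ if and only if its transform vanishes off $K$ (see \cite[Chapter II]{gamelin}). We write $\avg_\Delta$ for the area mean over $\Delta,$ and we note that
\begin{equation}\label{Mean}
\avg_{z\in\D(x,r)}\frac1{|\zeta-z|}\le\frac{C}{r+|\zeta-x|}.
\end{equation}

Let $\NN$ be the space of measures $\sigma\ll\mu$ that annihilate $\text{Rat}(K).$ It is a module over $\rikmu,$ and its annihilator in $L^\infty(\mu)$ is $\rikmu.$ The next lemma is known (compare \cite[section 5]{y1} and \cite[section 3]{y3}).

\begin{lemma}\label{Module}
Let $\sigma\in\NN$ and $u\in\rikmu.$ Then $\CT\sigma=0,~\area$-a.a. off $E,$ and $\CT(u\sigma)=\rho(u)\CT\sigma,~\area$-a.a. on $E.$ If $Z\subset E$ is measurable and $\CT\sigma=0,~\area_Z$-a.a. for every $\sigma\in\NN,$ then $\area(Z)=0.$
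\end{lemma}

\begin{proof}
For almost every $z\in K,$ the measure $\sigma_z=(\zeta-z)^{-1}\sigma$ is finite, has no atom at $z,$ and satisfies $\int q\,d\sigma_z=q(z)\CT\sigma(z)$ for $q\in\text{Rat}(K).$ If $\CT\sigma(z)=0,$ then $\sigma_z\in\NN.$ Otherwise $z\in E$ and $\sigma_z/\CT\sigma(z)$ serves as $\mu_z.$ This gives the first two claims.

Suppose that $\lambda\in Z$ is a density point of $Z,$ and take $\sigma=(\zeta-\lambda)\mu_\lambda\in\NN.$ Then $\CT\sigma(z)=1+(z-\lambda)\CT\mu_\lambda(z).$ By \eqref{Mean}, the mean of $|\CT\sigma-1|$ over $\D(\lambda,r)$ tends to zero with $r.$ So $\CT\sigma$ cannot vanish almost everywhere on $Z.$
\end{proof}

We use the following form of Carleson's theorem, due to Gamelin \cite{g70} (see also \cite{oh}).

\begin{theorem}\label{Gamelin}
Let $V\subset\C_\infty$ be a domain bounded by at most $m$ disjoint Jordan curves. If $f:V\to\C^n$ is analytic and $0<\delta\le|f|\le1,$ then $f\cdot g=1$ has an analytic solution on $V$ with $|g|\le C(m,n,\delta).$
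\end{theorem}

For a bilinear form $M$ on a finite-dimensional Hilbert space, $\|M\|_1$ and $\|M\|_2$ denote the trace norm and the Hilbert--Schmidt norm of its matrix in an orthonormal basis. If $M|_I$ is the restriction to $I\times I,$ the pinching inequality \cite[Chapter IV]{bhatia} gives
\begin{equation}\label{Pinch}
\|M|_I\|_1+\|M|_{I^\perp}\|_1\le\|M\|_1.
\end{equation}

\section{\textbf{Proof of Theorem \ref{Calculus}}}

Let $\tilde f:\C\to X_f$ be a Borel function equal to $\rho(f),~\area_E$-a.a. By Lemma \ref{Module},
\begin{equation}\label{Poly}
\CT(p(f)\sigma)=p(\tilde f)\,\CT\sigma,\quad\area\text{-a.a.},
\end{equation}
for all $\sigma\in\NN$ and all polynomials $p.$ Set $P_r(z)=r(r+|z|)^{-3}.$ Constants in this section may depend on $f$ and $\Phi.$

\begin{lemma}\label{Quadratic}
For each disk $\Delta=\D(x,r)$ there is $w_\Delta\in X_f$ such that
\[
r^{-3}\int_\Delta|\CT\sigma|\,|\tilde f-w_\Delta|^2d\area\le C\,(P_r*|\sigma|)(x),\qquad\sigma\in\NN.
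\]
\end{lemma}

\begin{proof}
Fix $j.$ For almost all $z_0,z_1\in\Delta,$ apply \eqref{Poly} to
\[
p(w)=(w_j-\tilde f_j(z_0))(w_j-\tilde f_j(z_1)).
\]
Then $\CT(p(f)\sigma)$ vanishes at $z_0$ and $z_1.$ Subtracting from the Cauchy kernel its linear interpolant at these two points, we get
\[
p(\tilde f(z))\,\CT\sigma(z)=\int\frac{(z-z_0)(z-z_1)}{(\zeta-z)(\zeta-z_0)(\zeta-z_1)}\,p(f(\zeta))\,d\sigma(\zeta).
\]
Take absolute values, average over $z,z_0,z_1\in\Delta,$ and use \eqref{Mean}. With $m_j(z)=\avg_{z_0\in\Delta}|\tilde f_j(z)-\tilde f_j(z_0)|,$ the result is
\[
\avg_\Delta|\CT\sigma|\,m_j^2\le Cr\,(P_r*|\sigma|)(x).
\]
Put $m=\sum m_j$ and choose $z_*\in\Delta$ with $m(z_*)\le\avg_\Delta m.$ For every $z,$ the triangle inequality gives $\avg_\Delta m\le2m(z),$ and hence $|\tilde f(z)-\tilde f(z_*)|\le m(z)+m(z_*)\le3m(z).$ Take $w_\Delta=\tilde f(z_*).$
\end{proof}

\begin{lemma}\label{Measure}
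Let $\eta\ll\mu$ be a finite positive measure, and let $v\in L^1(\area)$ vanish off $K.$ Suppose that for each disk $\Delta=\D(x,r)$ there is a measure $\tau_\Delta$ with
\[
|\tau_\Delta|\le\eta,\qquad r^{-3}\int_\Delta|v-\CT\tau_\Delta|\,d\area\le(P_r*\eta)(x).
\]
Then $v=\CT\tau,~\area$-a.a., where $\tau\in\NN$ and $|\tau|\le C\eta.$
\end{lemma}

\begin{proof}
Let $\varphi_r$ be a standard mollifier supported in $\D(0,r).$ At the point $x,$
\[
|\bar\partial v*\varphi_r|\le\pi|\tau_\Delta*\varphi_r|+|(v-\CT\tau_\Delta)*\bar\partial\varphi_r|\le C\,P_r*\eta.
\]
Since $P_r/\pi$ is an approximate identity, $|\langle\bar\partial v,\psi\rangle|\le C\int|\psi|\,d\eta$ for every test function $\psi.$ Thus $\tau=-\bar\partial v/\pi$ is a measure with $|\tau|\le C\eta.$ By Weyl's lemma and Liouville's theorem, $v=\CT\tau.$ As $v$ vanishes off $K,$ we have $\tau\in\NN.$
\end{proof}

\begin{proof} (Theorem \ref{Calculus}):
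(1) We may assume $\Phi\in C^2_c(\C^n).$ For $w\in X_f,$ the first-order Taylor polynomial $L_w$ of $\Phi$ at $w$ is analytic, and $|\Phi(w')-L_w(w')|\le C|w'-w|^2.$ Given $\sigma\in\NN,$ take
\[
v=\Phi(\tilde f)\,\CT\sigma,\qquad\tau_\Delta=L_{w_\Delta}(f)\sigma,\qquad\eta=C|\sigma|.
\]
By \eqref{Poly} and Lemma \ref{Quadratic}, Lemma \ref{Measure} applies. We obtain a linear map $T:\NN\to\NN$ with $\CT(T\sigma)=\Phi(\tilde f)\,\CT\sigma$ and $|T\sigma|\le C|\sigma|.$

Identify measures with their densities in $L^1(\mu).$ For $\sigma,\sigma'\in\NN,$ off a single $\mu$-null set we have $|T\sigma-cT\sigma'|\le C|\sigma-c\sigma'|$ for a countable dense set of scalars $c,$ and hence for all $c.$ It follows that $\sigma'\,T\sigma=\sigma\,T\sigma',~\mu$-a.a. Using a dense sequence in $\NN,$ we find $u\in L^\infty(\mu)$ with $T\sigma=u\sigma$ for all $\sigma\in\NN.$ Since $T\sigma$ annihilates constants, $u$ annihilates $\NN,$ so $u\in\rikmu.$ Finally, $(\rho(u)-\Phi(\tilde f))\,\CT\sigma=0,~\area_E$-a.a. for every $\sigma\in\NN.$ Lemma \ref{Module} gives $\rho(u)=\Phi(\tilde f),$ and $u$ is unique because $\rho$ is injective.

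(2) Let $\nu\ll\mu$ annihilate the ideal, so that $f_j\nu\in\NN$ for each $j.$ By \eqref{Poly}, $\tilde f_i\,\CT(f_j\nu)=\tilde f_j\,\CT(f_i\nu).$ Therefore
\[
v=|\tilde f|^{-2}\sum_j\overline{\tilde f_j}\;\CT(f_j\nu)
\]
satisfies $\CT(p(f)\nu)=p(\tilde f)v$ whenever $p(0)=0.$ For a disk $\Delta,$ put
\[
p_\Delta(w)=1-\Big(1-\frac{\overline{w_\Delta}\cdot w}{|w_\Delta|^2}\Big)^2,\qquad\tau_\Delta=p_\Delta(f)\nu.
\]
Then $|\tau_\Delta|\le C|f||\nu|$ and $|v-\CT\tau_\Delta|\le C\sum_j|\CT(f_j\nu)|\,|\tilde f-w_\Delta|^2.$ Lemmas \ref{Quadratic} and \ref{Measure} give $v=\CT\tau$ with $\tau\in\NN$ and $|\tau|\le C|f||\nu|.$ Since $\CT(f_j\tau)=\tilde f_jv=\CT(f_j\nu),$ the measures $\tau$ and $\nu$ agree on $\{f\ne0\}.$

In the special case $\nu\in\NN$ we have $v=\CT\nu$ and $\tau=\nu,$ so $|\nu|\le C|f||\nu|.$ Thus every member of $\NN$ vanishes on $\{f=0\},$ and this set is $\mu$-null by purity. For general $\nu$ we conclude that $\nu=\tau\in\NN.$ The Hahn--Banach theorem finishes the proof.
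\end{proof}

\section{\textbf{Tree domains and some lemmas}}

In sections 4--6 we fix a tree domain $\Omega$ and an analytic map $f:\Omega\to\C^n$ with $|f|\le\frac14.$ Constants depend only on $A,\theta,n$ and on parameters that we indicate. Each vertex $Q$ has diameter at most $A\ell(Q)$ and contains a disk of radius $8\ell(Q).$ Hence the number of children of a vertex is bounded by some $b=b(A,\theta).$

Fix $m_0\ge1$ with $A\theta^{m_0}\le1,$ and let $m>m_0.$ Remove from $\C_\infty$ the closure of each vertex of generation $m.$ For each childless vertex $Q$ of earlier generation, remove also a closed smooth Jordan domain that contains $F\cap Q$ in its interior and lies within distance $\ell_0\theta^m$ of it. This is possible because $F\cap Q$ is connected and has connected complement. Call the remaining domain $G=G_m.$ Then $\overline G\subset\Omega,$ and each compact subset of $\Omega$ lies in $G_m$ for large $m.$ No constant below depends on $m.$

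Let $\TT_0$ be the finite tree of vertices of generation at most $m-m_0.$ From now on, {\em vertex} means a vertex of $\TT_0.$ A vertex is {\em terminal} if it has no children in $\TT_0.$ By (T1),
\begin{equation}\label{Sep}
\dist(\partial Q,\C\setminus G)\ge4\ell(Q),\qquad Q\in\TT_0.
\end{equation}
Let $V_Q$ be $G\cap Q$ with the closures of the children of $Q$ removed, and let $V_\infty$ be the exterior of the root. Each of these domains has at most $b^{m_0}+1$ boundary curves. Put
\[
\Gamma_Q(t)=\{z:\dist(z,\partial Q)\le t\ell(Q)\},\qquad\epsilon(Q)=\diam f(\Gamma_Q(1))\le\tfrac12,
\]
and fix a point $w_Q\in f(\partial Q).$

If $Q$ is terminal, let $W_Q=\Gamma_Q(1).$ Otherwise let $W_Q$ be the union of $\Gamma_Q(1),$ $\overline{V_Q},$ and the sets $\Gamma_{Q'}(1)$ for the children $Q'$ of $Q.$ The set $W_Q$ is connected, has diameter at most $(A+2)\ell(Q),$ and is at distance at least $3\theta\ell(Q)$ from $\C\setminus G.$ Let $U_Q$ be its open $2\theta\ell(Q)$-neighborhood.

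\begin{lemma}\label{Harnack}
There is an integer $B=B(A,\theta)$ with the following property. If $u,g_1,\dots,g_j$ are analytic on $U_Q$ and $|g_i|\le1,$ then for $z\in W_Q$ and $r=\theta\ell(Q)/2,$
\begin{equation}\label{Har}
|u(z)|\prod_i\Big(\sup_{W_Q}|g_i|\Big)^B\le\avg_{\D(z,r)}|ug_1\cdots g_j|.
\end{equation}
Consequently, for each child $Q'$ of $Q,$
\begin{equation}\label{UC}
\diam f(W_Q)\le2\sqrt n\,\min(\epsilon(Q),\epsilon(Q'))^{1/B}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that no $g_i$ vanishes identically. The function $v=\log(1/|g_i|)$ is nonnegative and superharmonic. For $z_0,z_1\in W_Q$ with $|z_0-z_1|\le r,$
\[
\avg_{\D(z_1,r)}v\le4\avg_{\D(z_0,2r)}v\le4\avg_{\D(z_0,r)}v\le4v(z_0).
\]
Any two points of $W_Q$ are joined by a chain of boundedly many such steps. Hence $\avg_{\D(z,r)}v\le B\inf_{W_Q}v.$ Combine this with the subharmonicity of $\log|u|$ and Jensen's inequality to get \eqref{Har}. For \eqref{UC}, take $u=1$ and $g_1=f_l-f_l(z),$ where $z$ lies on $\partial Q$ or $\partial Q'$ and $1\le l\le n.$
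\end{proof}

We say that a measure $\sigma$ on $\partial G$ is {\em annihilating} if it annihilates every function analytic near $\overline G.$ Put $h=\CT\sigma$ on $G,$ and let $\sigma_Q$ be the restriction of $\sigma$ to $Q.$ Then $h=O(z^{-2})$ at infinity, and $\CT(u\sigma)=uh$ on $G$ whenever $u$ is analytic near $\overline G.$ For such $u,$ Fubini's theorem gives
\begin{equation}\label{Period}
\int_{\partial Q}uh\,dz=-2\pi i\int_Qu\,d\sigma.
\end{equation}
The same identity holds if $u$ is analytic near $\overline Q.$ When $Q$ is terminal it therefore holds for all $u$ analytic near $\overline{V_Q},$ since the Cauchy integral formula splits $u$ into a sum of functions of these two kinds. Define
\[
H(Q)=\ell(Q)\sup_{\Gamma_Q(1/2)}|h|.
\]

We identify a vertex $Q$ with the {\em cell} $Q\cap\partial G.$ Below the terminal vertices we continue the tree indefinitely, splitting each cell into finitely many nonempty Borel cells. We arrange that a cell $P$ of generation $j$ has diameter at most $A\ell(P),$ where $\ell(P)=\ell_0\theta^j.$ Each generation of cells is then a partition of $\partial G.$ Write $P\le Q$ if $P$ is $Q$ or a descendant of $Q.$ An {\em antichain} is a family of pairwise incomparable cells. For any measure $\tau$ on $\partial G,$ set
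\[
[\tau]_Q=\sum_{P\le Q}\frac{\ell(P)}{\ell(Q)}\,|\tau(P)|.
\]

\begin{lemma}\label{Inner}
If $Q$ is a vertex, $k\ge0,$ and $\dist(z,\partial G)\ge\theta\ell(Q),$ then
\[
|(\CT\tau_Q)^{(k)}(z)|\le C_k\,\ell(Q)^{-k-1}[\tau]_Q.
\]
\end{lemma}

\begin{proof}
On $\partial G,$ the function $\phi(\zeta)=(\zeta-z)^{-k-1}$ is bounded by $C_k\ell(Q)^{-k-1}$ and has Lipschitz constant at most $C_k\ell(Q)^{-k-2}.$ Choose a point $x_P$ in each cell, and let $\widehat P$ denote the parent of $P.$ The lemma follows from
\[
\int_Q\phi\,d\tau=\phi(x_Q)\tau(Q)+\sum_{P<Q}\big(\phi(x_P)-\phi(x_{\widehat P})\big)\tau(P).\qedhere
\]
\end{proof}

Let $\PP_s$ be the Hilbert space of polynomials on $\C^n$ of degree at most $s,$ with the monomials as an orthonormal basis. Fix $s$ and an annihilating measure $\sigma.$ For each cell, define
\begin{gather*}
M_P(p,q)=\int_Pp(f)q(f)\,d\sigma,\qquad p,q\in\PP_s,\\
D(P)=\sum_{t=1}^2\Big(\sum_{\widehat{P'}=P}\|M_{P'}\|_t-\|M_P\|_t\Big)\ge0,\qquad
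D^*(Q)=\sum_{P\le Q}\frac{\ell(P)}{\ell(Q)}D(P).
\end{gather*}
Measuring cancellation by the growth of an $L^1$ norm along a martingale is a familiar device; see, for instance, \cite{asw}. By \eqref{Period}, $\|M_Q\|_t\le CH(Q)$ for vertices $Q.$

\begin{lemma}\label{Moments}
The following hold with constants $C$ depending on $s.$

(1) $\sum_PD^*(P)\le C\|\sigma\|.$

(2) For each vertex $Q$ and each $p\in\PP_s,$
\[
[p(f)\sigma]_Q\le2\Big|\int_Qp(f)\,d\sigma\Big|+C\|p\|\Big(D^*(Q)+\sqrt{H(Q)D^*(Q)}\Big).
\]

(3) Let $R$ be a vertex, let $J\le s,$ and let $I\subset\PP_s$ consist of the polynomials that vanish to order at least $J$ at $w_R.$ Let $\mathcal A$ be a finite antichain of cells $P\le R,$ and let $\mathcal B$ consist of the cells $P\le R$ that are strict ancestors of members of $\mathcal A.$ Then
\[
\sum_{P\in\mathcal A}\big\|M_P|_I\big\|_1\le CH(R)\epsilon(R)^J+\sum_{P\in\mathcal B}D(P).
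\]
\end{lemma}

\begin{proof}
(1) The sum of the $D(P)$ telescopes, and the sum of $\|M_P\|_t$ over any one generation is at most $C\|\sigma\|.$ Also $\sum D^*\le2\sum D.$

(2) Let $D_j(Q)$ be the sum of $D(P)$ over the cells $P\le Q$ that are fewer than $j$ generations below $Q.$ Then
\begin{equation}\label{Dj}
\sum_{j\ge0}\theta^jD_j(Q)\le D^*(Q).
\end{equation}
In the next sums $P$ runs over the cells exactly $j$ generations below $Q.$ We have $\sum M_P=M_Q$ and $\sum\|M_P\|_2\le\|M_Q\|_2+D_j(Q).$ If $M_Q\ne0,$ write $M_P=t_PM_Q/\|M_Q\|_2+M_P^\perp,$ with $M_P^\perp$ orthogonal to $M_Q.$ Then $\sum t_P=\|M_Q\|_2,$ and Minkowski's inequality gives
\[
\Big(\sum|t_P|\Big)^2+\Big(\sum\|M_P^\perp\|_2\Big)^2\le\big(\|M_Q\|_2+D_j(Q)\big)^2.
\]
It follows that
\[
\sum|M_P(p,1)|\le|M_Q(p,1)|+\|p\|\Big(2D_j(Q)+\sqrt{2\|M_Q\|_2D_j(Q)}\Big).
\]
This also holds if $M_Q=0.$ Multiply by $\theta^j,$ sum, and use \eqref{Dj} and the Cauchy--Schwarz inequality.

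(3) Splitting the cells of $\mathcal B$ into their children produces a partition $\mathcal A'\supset\mathcal A$ of $R$ with $\sum_{\mathcal A'}\|M_P\|_1\le\|M_R\|_1+\sum_{\mathcal B}D(P).$ By \eqref{Pinch} and the triangle inequality,
\[
\sum_{\mathcal A'}\big\|M_P|_I\big\|_1\le\sum_{\mathcal A'}\|M_P\|_1-\big\|M_R|_{I^\perp}\big\|_1.
\]
By \eqref{Period}, $|M_R(p,q)|\le CH(R)\epsilon(R)^J\|p\|\|q\|$ when $p$ or $q$ lies in $I.$ Hence $\|M_R\|_1-\|M_R|_{I^\perp}\|_1\le CH(R)\epsilon(R)^J,$ and (3) follows.
\end{proof}

\section{\textbf{An embedding theorem for annihilating measures}}

This section is devoted to the following estimate.

\begin{theorem}\label{Embedding}
There is an integer $N=N(A,\theta)$ such that, for every annihilating measure $\sigma,$
\[
\sum_{Q\in\TT_0}H(Q)\,\epsilon(Q)^N\le C\|\sigma\|.
\]
\end{theorem}

It suffices to treat each coordinate of $f$ separately, so we take $n=1$ throughout the section. We may assume that $f$ is not constant and that $h\not\equiv0$ on $G.$ Put
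\[
\Lambda(Q)=\log_2(1/\epsilon(Q))\ge1,\qquad\widetilde H(Q)=\ell(Q)\sup_{\Gamma_Q(1)}|h|\ge H(Q).
\]
For a child $Q'$ of $Q,$ \eqref{UC} gives $\Lambda(Q')\ge\Lambda(Q)/B-1.$ Therefore
\begin{equation}\label{Lambda}
\Lambda(Q')\ge\Lambda(Q)/(2B).
\end{equation}

Let $\|u\|_Q$ be the norm of $u$ in $L^2(\Gamma_Q(1),\area).$ For an integer $d\ge1,$ define
\[
T_Q:\PP_d\to L^2(\Gamma_Q(1),\area),\quad T_Qp=p(f)h,\qquad\Psi(Q)=\big(\det T_Q^*T_Q\big)^{\frac1{2d+2}}.
\]
The connected set $f(\Gamma_Q(1))$ contains $d+1$ points at mutual distances at least $\epsilon(Q)/d.$ By Lagrange interpolation, $\sup_{W_Q}|p(f)|\ge c_d\,\epsilon(Q)^d\|p\|.$ Also $|p(f)|\le2\|p\|.$ Applying \eqref{Har} with $u=h,$ $g_1=p(f)/(2\|p\|),$ and $z\in\Gamma_Q(1/2),$ we obtain
\begin{equation}\label{Lower}
\|T_Qp\|\ge c_d\,H(Q)\epsilon(Q)^{Bd}\|p\|.
\end{equation}
As $\Psi(Q)$ is the geometric mean of the singular values of $T_Q,$
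\begin{equation}\label{PsiBounds}
c_d\,H(Q)\epsilon(Q)^{Bd}\le\Psi(Q)\le C\widetilde H(Q).
\end{equation}

The next lemma says that $\Psi$ decays wherever there is little cancellation. The reason is that, for $p$ in a hyperplane, $p(f)h$ is then close to a function analytic throughout $Q.$

\begin{lemma}\label{Decay}
There is $d=d(A,\theta)$ with the following property. For each $s\ge d$ there is $c_0=c_0(A,\theta,s)\in(0,1]$ such that every vertex $Q$ with $D^*(Q)\le c_0H(Q)\epsilon(Q)^{2Bd}$ satisfies
\[
\sum_{Q'\in\TT_0,\ \widehat{Q'}=Q}\Psi(Q')\le\tfrac12\Psi(Q).
\]
\end{lemma}

\begin{proof}
Write $\ell=\ell(Q)$ and $\kappa=1/(6b),$ and fix a child $Q'.$ In this proof, constants without a subscript do not depend on $d$ or $s.$ For $p\in\PP_d,$ split $u=p(f)h$ as
\[
u=u^{\rm in}+u^{\rm out},\qquad u^{\rm in}=\CT(p(f)\sigma_Q).
\]
By \eqref{Sep}, $u^{\rm out}$ is analytic on the $4\ell$-neighborhood of $Q.$

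Choose a smooth $\varphi$ that equals $1$ on the $\ell/2$-neighborhood of $Q,$ is supported in the $\ell$-neighborhood, and satisfies $|\nabla\varphi|\le C/\ell.$ For $z$ in the $\ell/4$-neighborhood of $Q,$ the Cauchy--Green formula gives
\[
u^{\rm out}(z)=-\frac1\pi\int\frac{u(\zeta)\,\bar\partial\varphi(\zeta)}{\zeta-z}\,d\area(\zeta).
\]
Here $u^{\rm in}$ contributes nothing, because $u^{\rm in}(\zeta)/(\zeta-z)$ is analytic near the support of $1-\varphi$ and is $O(\zeta^{-2})$ at infinity. Consequently
\[
\ell|u^{\rm out}|+\ell^2|(u^{\rm out})'|\le C\|u\|_Q
\]
on that neighborhood. The set $\Gamma_{Q'}(1)$ lies within distance $\ell/8$ of $Q.$ Hence $\|u^{\rm out}\|_{Q'}\le C\|u\|_Q.$ Moreover, $\|u^{\rm out}\|_{Q'}\le\kappa\|u\|_Q$ if $u^{\rm out}$ vanishes on a sufficiently fine net in $\Gamma_{Q'}(1).$ The number of points in this net is at most some $J=J(A,\theta).$

By Lemma \ref{Inner}, Lemma \ref{Moments} (2), and the hypothesis,
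\[
\|u^{\rm in}\|_{Q'}\le C\Big|\int_Qp(f)\,d\sigma\Big|+C_s\sqrt{c_0}\,H(Q)\epsilon(Q)^{Bd}\|p\|.
\]
By \eqref{Lower}, the last term is at most $\kappa\|u\|_Q$ once $c_0$ is small. By \eqref{Period} and the mean value property, $|\int_Qp(f)\,d\sigma|\le C\|u\|_Q.$

Thus $\|T_{Q'}p\|\le C\|T_Qp\|$ on $\PP_d,$ and $\|T_{Q'}p\|\le2\kappa\|T_Qp\|$ on a subspace of codimension at most $J+1.$ For $d>J,$ the min-max principle gives
\[
\Psi(Q')^{d+1}\le C^{J+1}(2\kappa)^{d-J}\,\Psi(Q)^{d+1}.
\]
Since $C$ and $J$ are independent of $d,$ we can choose $d$ so that $\Psi(Q')\le3\kappa\Psi(Q).$ There are at most $b$ children, and $3\kappa b=\frac12.$
\end{proof}

\begin{proof} (Theorem \ref{Embedding}):
Take $d$ from Lemma \ref{Decay}, choose $k\ge1$ with
\begin{equation}\label{kChoice}
4B^2b\,\theta^k\le\tfrac12,
\end{equation}
and set
\[
N_0=2Bd,\qquad s=N_0+k,\qquad N_1=B(2N_0+k),\qquad N=N_1+1.
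\]
Call a vertex $Q$ {\em marked} if it is the root or if $D^*(Q)>c_0H(Q)\epsilon(Q)^{N_0}.$ At the root, $H\le C\|\sigma\|$ by \eqref{Sep}. So the sum of $H\epsilon^{N_0}$ over the marked vertices is at most $C\|\sigma\|,$ by Lemma \ref{Moments} (1).

Fix a marked vertex $R.$ Let $\mathcal S$ be the set of unmarked vertices whose nearest marked ancestor is $R,$ and put
\[
m_R=H(R)\epsilon(R)^{N_0}+\sum_{Q\in\mathcal S\cup\{R\}}D^*(Q).
\]
Then $\sum_Rm_R\le C\|\sigma\|,$ so it is enough to prove
\begin{equation}\label{Goal}
\sum_{Q\in\mathcal S}H(Q)\epsilon(Q)^N\le Cm_R.
\end{equation}
For $0\le i\le k,$ define
\[
p_i(w)=w^i(w-w_R)^{2N_0},\qquad u_i=p_i(f)h,\qquad a(Q)=\sum_{i=0}^k[p_i(f)\sigma]_Q.
\]

{\em Step 1: bounds for $a(Q).$} We claim that
\begin{equation}\label{Anti}
\sum_{Q\in\mathcal A}a(Q)\le Cm_R\quad\text{for every antichain }\mathcal A\subset\mathcal S\cup\{R\}.
\end{equation}
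Let $I$ be as in Lemma \ref{Moments} (3) with $J=N_0.$ Each $p_i$ is a product of two members of $I$ of bounded norm, so $|\int_Pp_i(f)\,d\sigma|\le C\|M_P|_I\|_1.$ Apply Lemma \ref{Moments} (3) to the cells exactly $j$ generations below members of $\mathcal A.$ The sum of $\|M_P|_I\|_1$ over these cells is at most $Cm_R+\sum_{Q\in\mathcal A}D_j(Q).$ Multiplying by $\theta^j$ and using \eqref{Dj}, we get \eqref{Anti}.

The sum of $\|M_P\|_1$ over the cells $j$ generations below $Q$ is at most $\|M_Q\|_1+D_j(Q).$ Since vertices of $\mathcal S$ are unmarked, this gives
\begin{equation}\label{aH}
a(Q)\le C\big(H(Q)+D^*(Q)\big)\le CH(Q),\qquad Q\in\mathcal S.
\end{equation}

{\em Step 2: a recursion.} For $Q\in\mathcal S,$ let
\[
\omega(Q)=\ell(Q)^{k+1}\max_i\sup_{\Gamma_Q(2)}|u_i^{(k)}|.
\]
Define $\omega(R)$ in the same way, but with $\Gamma_R(1/4)$ in place of $\Gamma_R(2).$ Cauchy's estimates give $\omega(R)\le CH(R)\epsilon(R)^{2N_0}\le Cm_R.$

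Let $Q'\in\mathcal S$ be a child of $Q.$ Split $u_i=u_i^{\rm in}+u_i^{\rm out}$ relative to $Q,$ as in Lemma \ref{Decay}. Because $\theta\le\frac18,$ the set $\Gamma_{Q'}(2)$ lies in $Q\cup\Gamma_Q(1/4).$ By the maximum principle, the supremum of $|(u_i^{\rm out})^{(k)}|$ on $\Gamma_{Q'}(2)$ is at most its supremum on $\Gamma_Q(1/4).$ Lemma \ref{Inner} bounds $(u_i^{\rm in})^{(k)}$ on both sets. Hence
\begin{equation}\label{Rec}
\omega(Q')\le\theta^{k+1}\omega(Q)+C_1a(Q).
\end{equation}

We also need a lower bound for $\omega.$ Differentiating $(f(\zeta)-f(z))^ku_0(\zeta)$ $k$ times at $\zeta=z$ yields
\[
k!\,f'(z)^ku_0(z)=\sum_{i=0}^k\binom ki(-f(z))^{k-i}u_i^{(k)}(z).
\]
So for $Q\in\mathcal S$ and $\ell=\ell(Q),$
\[
\ell\,|h|\,|f-w_R|^{2N_0}\,|\theta\ell f'|^k\le C\omega(Q)\quad\text{on }\Gamma_Q(2).
\]
The functions $f-w_R$ and $\theta\ell f'$ are bounded by $1$ on $U_Q.$ Each has supremum at least $c\,\epsilon(Q)$ on $\Gamma_Q(1),$ since any two points of this set are joined in it by a path of length at most $(A+2)\ell.$ By \eqref{Har},
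\begin{equation}\label{omegaLower}
\widetilde H(Q)\,\epsilon(Q)^{N_1}\le C\omega(Q),\qquad Q\in\mathcal S.
\end{equation}

{\em Step 3: reduction to active vertices.} Call $P\in\mathcal S$ {\em active} if $C_1a(P)\ge\frac12\theta^k\omega(P).$ Let $P'\in\mathcal S$ be a child of $P.$ By \eqref{Rec} and \eqref{Anti},
\[
\omega(P')\le\begin{cases}Cm_R,&P=R,\\ Ca(P),&P\text{ active},\\ \theta^k\omega(P),&\text{otherwise}.\end{cases}
\]
Given $Q\in\mathcal S,$ let $P$ be its nearest strict ancestor that is either active or equal to $R,$ and suppose that $P$ lies $j$ generations above $Q.$ By \eqref{Lambda},
\[
\epsilon(Q)\le2\Lambda(Q)^{-2}\le2(2B)^{2j}\Lambda(P)^{-2}.
\]
If $P$ is active, \eqref{omegaLower} now gives
\[
H(Q)\epsilon(Q)^N\le C\omega(Q)\epsilon(Q)\le C(4B^2\theta^k)^j\,\frac{a(P)}{\Lambda(P)^2}.
\]
If $P=R,$ the same holds with $m_R$ in place of $a(P).$ At most $b^j$ vertices lie $j$ generations below $P.$ By \eqref{kChoice},
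\begin{equation}\label{Active}
\sum_{Q\in\mathcal S}H(Q)\epsilon(Q)^N\le Cm_R+C\sum_{P\text{ active}}\frac{a(P)}{\Lambda(P)^2}.
\end{equation}

{\em Step 4: summation.} For an active $P,$ the estimates \eqref{PsiBounds}, \eqref{aH}, and \eqref{omegaLower} give
\[
c\,\epsilon(P)^{N_1}\le\frac{a(P)}{\Psi(P)}\le C\epsilon(P)^{-Bd}.
\]
For $j\in\mathbb Z,$ let $\mathcal S_j$ be the set of active $P$ with $2^j\le a(P)/\Psi(P)<2^{j+1}.$ Then $\Lambda(P)\ge c(1+|j|)$ on $\mathcal S_j.$ Let $\mathcal A_j$ be the antichain of maximal members of $\mathcal S_j.$ Lemma \ref{Decay} applies at every vertex of $\mathcal S.$ So for $P\in\mathcal A_j,$ the sum of $\Psi(Q)$ over $Q\in\mathcal S$ with $Q\le P$ is at most $2\Psi(P).$ Using \eqref{Anti}, we get
\[
\sum_{\mathcal S_j}a\le2^{j+1}\sum_{\mathcal S_j}\Psi\le2^{j+2}\sum_{\mathcal A_j}\Psi\le4\sum_{\mathcal A_j}a\le Cm_R.
\]
The last sum in \eqref{Active} is therefore at most $Cm_R\sum_j(1+|j|)^{-2}.$ This proves \eqref{Goal}.
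\end{proof}

\section{\textbf{Proof of Theorem \ref{Corona}}}

After scaling, we assume $\delta\le|f|\le\frac14.$ Constants may now depend on $\delta.$ Let $N$ be as in Theorem \ref{Embedding}. We solve the equation on each piece $V_Q$ and then pass to $G$ by duality. The stopping time is in the spirit of \cite{c62}, and the use of duality is standard in corona problems (see \cite{g80}).

We select {\em stopping vertices} from the top down. The root is one. Any other vertex $Q$ is a stopping vertex if $|w_Q-w_R|>\delta/4,$ where $R$ is the nearest stopping vertex strictly above $Q.$ Let $R(Q)$ be the nearest stopping vertex at or above $Q,$ so that $|w_Q-w_{R(Q)}|\le\delta/4.$

For a stopping vertex $R,$ the map $\gamma_R(w)=\overline{w_R}/(\overline{w_R}\cdot w)$ is analytic and bounded by $4/\delta$ for $|w-w_R|\le3\delta/4,$ and $w\cdot\gamma_R(w)=1.$ Let $\pi_Q$ be the Taylor polynomial of $\gamma_{R(Q)}$ at $w_Q$ of degree $BN-1.$ Its coefficients are bounded. For $|w|\le1,$
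\begin{equation}\label{Taylor}
\begin{aligned}
|1-w\cdot\pi_Q(w)|&\le C|w-w_Q|^{BN},\\
|\pi_Q(w)-\pi_{\widehat Q}(w)|&\le C\big(|w-w_Q|+|w-w_{\widehat Q}|\big)^{BN}\quad\text{if }R(Q)\ne Q.
\end{aligned}
\end{equation}
Indeed, these follow from Taylor's theorem when the distances on the right are at most $\delta/4,$ and from boundedness otherwise.

Apply Theorem \ref{Gamelin} on slightly larger domains. We obtain solutions $g_Q^0$ and $g_\infty$ of $f\cdot g=1$ that are analytic near $\overline{V_Q}$ and $\overline{V_\infty},$ respectively, and are bounded by $C.$ Define
\[
g_Q=\pi_Q(f)+\big(1-f\cdot\pi_Q(f)\big)g_Q^0.
\]
Then $f\cdot g_Q=1$ and $|g_Q|\le C.$ If $Q$ is not the root, \eqref{UC} shows that $|f-w_{\widehat Q}|\le C\epsilon(Q)^{1/B}$ on $\partial Q.$ By \eqref{Taylor}, on $\partial Q$ we have
\begin{equation}\label{Close}
\begin{gathered}
|g_Q-\pi_Q(f)|+|g_{\widehat Q}-\pi_{\widehat Q}(f)|\le C\epsilon(Q)^N,\\
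|g_Q-g_{\widehat Q}|\le C\epsilon(Q)^N\quad\text{if $Q$ is not a stopping vertex}.
\end{gathered}
\end{equation}

\begin{lemma}\label{Stopping}
Let $\sigma$ be annihilating and $h=\CT\sigma.$ For each stopping vertex $Q$ other than the root, let $p_Q$ be a polynomial of degree at most $2BN$ and norm at most $1.$ Then
\[
\sum_Q\Big|\int_{\partial Q}p_Q(f)h\,dz\Big|\le C\|\sigma\|.
\]
\end{lemma}

\begin{proof}
Use Lemma \ref{Moments} with $s=2N.$ Fix a stopping vertex $R,$ and let $I$ be as in part (3) of that lemma with $J=N.$ The stopping vertices $Q$ with $R(\widehat Q)=R$ form an antichain $\mathcal A_R.$

For $Q\in\mathcal A_R,$ choose a coordinate $l$ with $|(w_Q-w_R)_l|\ge\delta/(4\sqrt n),$ and put $q(w)=((w-w_R)_l)^N.$ Let $\tilde p$ be the Taylor polynomial of $p_Q/q^2$ at $w_Q$ of degree $N-1.$ Then $q$ and $q\tilde p$ are members of $I$ of bounded norm, and $|p_Q-q^2\tilde p|\le C|w-w_Q|^N$ for $|w|\le1.$ By \eqref{Period},
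\[
\Big|\int_{\partial Q}p_Q(f)h\,dz\Big|\le C\big\|M_Q|_I\big\|_1+CH(Q)\epsilon(Q)^N.
\]
Lemma \ref{Moments} (3) gives
\[
\sum_{Q\in\mathcal A_R}\big\|M_Q|_I\big\|_1\le CH(R)\epsilon(R)^N+\sum_{P\in\TT_0,\ R(P)=R}D(P).
\]
Now sum over $R,$ using Theorem \ref{Embedding} and Lemma \ref{Moments} (1).
\end{proof}

\begin{proof} (Theorem \ref{Corona}):
By Theorem \ref{Gamelin} there is a solution $g^*$ of $f\cdot g^*=1$ analytic near $\overline G,$ with a bound that may depend on $m.$ Let $Y$ be the space of maps $Uf,$ where $U$ is an antisymmetric matrix of functions analytic near $\overline G.$ Every member of $g^*+Y$ is again a solution. We show that the distance from $g^*$ to $Y$ in $C(\partial G,\C^n)$ is at most $C.$

By the Hahn--Banach theorem, it suffices to bound $|\int g^*\cdot d\nu|$ when $\nu$ is a $\C^n$-valued measure on $\partial G$ that annihilates $Y$ and has norm at most $1.$ For such $\nu,$ the measures
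\[
\sigma_{ij}=f_i\nu_j-f_j\nu_i
\]
are annihilating and have norm at most $1.$ Put $\tau=\nu-(g^*\cdot\nu)f.$ Its components $\tau_j=\sum_ig_i^*\sigma_{ij}$ are annihilating, and $\sigma_{ij}=f_i\tau_j-f_j\tau_i.$ Let $v=\CT\tau$ and $h_{ij}=\CT\sigma_{ij}=f_iv_j-f_jv_i.$ At any point of $G$ where $f\cdot g=f\cdot g'=1,$
\begin{equation}\label{Bracket}
(g-g')\cdot v=\sum_{i,j}g'_ig_jh_{ij}=\sum_{i,j}g'_i(g_j-g'_j)h_{ij}.
\end{equation}

On $Q\cap\partial G,$ with $Q$ terminal, we have $g^*\cdot\nu=g_Q\cdot\nu-g_Q\cdot\tau.$ These sets partition $\partial G,$ and $|g_Q|\le C.$ Hence \eqref{Period} gives
\[
\Big|\int g^*\cdot d\nu\Big|\le C+\frac1{2\pi}\Big|\sum_{Q\text{ terminal}}\int_{\partial Q}g_Q\cdot v\,dz\Big|.
\]
Apply Cauchy's theorem in $V_\infty$ and in each $V_Q$ with $Q$ not terminal. The last sum becomes
\[
\sum_{Q\in\TT_0}\int_{\partial Q}(g_Q-g_{\widehat Q})\cdot v\,dz,
\]
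where $g_{\widehat Q}$ means $g_\infty$ when $Q$ is the root.

Let $H_{ij}(Q)$ denote $H(Q)$ for the measure $\sigma_{ij}.$ By \eqref{Bracket}, the root contributes at most $C.$ By \eqref{Close} and \eqref{Bracket}, a vertex that is not a stopping vertex contributes at most $C\sum_{i,j}H_{ij}(Q)\epsilon(Q)^N.$ Up to an error of the same size, each remaining vertex contributes
\[
\sum_{i,j}\int_{\partial Q}(\pi_{\widehat Q})_i(f)\,(\pi_Q)_j(f)\,h_{ij}\,dz.
\]
Theorem \ref{Embedding} and Lemma \ref{Stopping} show that the total is at most $C.$

By the maximum principle, $f\cdot g=1$ has a solution on $G_m$ bounded by a constant independent of $m.$ A subsequence of these solutions converges locally uniformly on $\Omega$ to the required $g.$
\end{proof}

\begin{proof} (Corollary \ref{Cantor}):
We check that $\C_\infty\setminus F$ is a tree domain. It is connected because $F$ is totally disconnected. Choose a square grid with one square, of side $t_0,$ containing $F$ in its interior, and refine it to grids of side $t_j=8^{-j}t_0.$ Let $O_j$ be the union of the open squares of side $5t_j/2$ concentric with those closed squares of the $j$th grid that meet $F.$ Then $\dist(\partial O_j,F)\ge3t_j/4$ and $\overline{O_{j+1}}\subset O_j.$

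If two of the enlarged squares overlap, the points of $F$ in the corresponding grid squares are within $5t_j$ of each other. By uniform disconnectedness, each component of $O_j$ is therefore made of boundedly many squares. A left edge and a right edge of enlarged squares are never collinear, and the same holds for top and bottom edges. So $\partial O_j$ is a finite disjoint union of Jordan polygons, each of length at most $Ct_j.$ Take as generation $j$ the maximal Jordan domains bounded by these polygons. Then (T1)--(T3) hold with $\theta=\frac18$ and $\ell_0=3t_0/32.$

Finally, let $x\ne y$ be points of the middle-thirds square, and let $3^{-j}$ be the side of the smallest square of the construction that contains both. Any chain from $x$ to $y$ in the set has a step of length at least $3^{-j-1}>|x-y|/5.$ So this set is uniformly disconnected.
\end{proof}

\begin{proof} (Corollary \ref{Joint}):
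Here $X_f$ is the closure of $\rho(f)(\Omega),$ which is contained in the joint spectrum. If $w\notin X_f,$ then Theorem \ref{Corona} and conformal invariance give a tuple $g$ in $\rikmu$ with $(f-w)\cdot g=1.$ In the operator setting this yields $\sum(f_j(S)-w_j)g_j(S)=I$ with commuting operators, so the Koszul complex at $w$ is exact.
\end{proof}

\begin{remark}
For an example of Corollary \ref{Joint}, let $F$ be the middle-thirds square together with a closed disk of radius $3^{-j}/100$ at the center of each square of side $3^{-j}$ in its construction. Slightly enlarged squares and doubled disks, taken two generations at a time, show that $\C_\infty\setminus F$ is a tree domain with $\theta=\frac19.$ Let $\Omega$ be its image under inversion about the center of the largest disk, let $K=\overline\Omega,$ and let $\mu=\area_K.$ Every small disk centered on $\partial K$ contains a disk of comparable radius outside $K.$ Hence $\text{Rat}(K)$ is pointwise boundedly dense in $H^\infty(\Omega)$ \cite{gg71}, and $\rikmu=H^\infty(\Omega).$
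\end{remark}

\begin{remark}\label{Open}
We have not decided whether the ideal in Theorem \ref{Calculus} (2) always contains $1.$ To see the strength of that statement, let $K$ consist of the origin and disjoint closed, smoothly bounded, finitely connected domains $\overline{\Omega_j}$ shrinking to it, and let $\mu=\area_K.$ Then $\rikmu$ is the $\ell^\infty$ direct sum of the algebras $H^\infty(\Omega_j).$ A positive answer would thus remove the dependence on $m$ in Theorem \ref{Gamelin} and prove the corona theorem for all plane domains. Our argument uses the tree structure in two ways: the curves $\partial Q$ stay away from the boundary, and Lemma \ref{Harnack} carries the smallness of a bounded analytic function from one curve to the next.
\end{remark}

\end{document}
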